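\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\kk}{\Bbbk}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ZZ}{\mathfrak Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\BrPic}{\operatorname{BrPic}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cop}{\mathrm{cop}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rev}{\mathrm{rev}}

\theoremstyle{plain}
\newtheorem{lema}{Lemma}[section]
\newtheorem{theorem}[lema]{Theorem}
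\newtheorem{prop}[lema]{Proposition}
\newtheorem{cor}[lema]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[lema]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[lema]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Graded Hopf algebras and cuspidal support]
{On graded finite-dimensional Hopf algebras \\ and the cuspidal support of a finite tensor category}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every finite-dimensional $\Z$-graded Hopf algebra has a triangular decomposition and is Morita equivalent to a bosonization. We then show that every finite tensor category is Morita equivalent to an iterated bosonization of connected graded Hopf algebras over a category whose Brauer--Picard group contains no torus, and that the latter is unique up to Morita equivalence. This provides a Morita invariant substitute for the coradical in the lifting method. The results hold in any characteristic and require no form of the Chevalley property.
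\end{abstract}

\maketitle

\section*{Introduction}

Let $\kk$ be an algebraically closed field. This paper deals with the structure of arbitrary finite-dimensional Hopf algebras over $\kk$ and, more generally, of finite tensor categories.

Most classification results in the non-semisimple case come from the lifting method of Andruskiewitsch and Schneider \cite{AS}. If the coradical $H$ of a Hopf algebra $A$ is a Hopf subalgebra, then $\gr A$ is a bosonization $R\# H$ of a connected graded braided Hopf algebra $R$, by a theorem of Radford \cite{Ra}. One determines $R$ and then the deformations of $R\#H$. In characteristic zero, these are cocycle deformations when $H$ is the algebra of an abelian group \cite{An, AG}, and also when $H$ is the function algebra of a dihedral group $\mathbb D_m$ with $m=4a\geq 12$, as shown by Fantino, Garc\'ia and Mastnak \cite{FGM}. A proof of generation in degree one for all pointed Hopf algebras was recently proposed in \cite{Xi}. When $A$ is a cocycle deformation of $R\#H$, the two are \emph{Morita equivalent}: their categories of Yetter--Drinfeld modules are braided equivalent.

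In general the coradical is not a subalgebra. Andruskiewitsch and Cuadra \cite{AC} replace it by the subalgebra it generates, but this gives no information on Hopf algebras generated by their coradical, such as the dual of a small quantum group; see \cite{XH} for recent work on this class. Moreover, neither object is preserved by duality or by Morita equivalence, although Morita equivalence is an effective tool in the classification \cite{AA}. Two questions arise:
\begin{enumerate}
\item[$(a)$] which Hopf algebras are Morita equivalent to a non-trivial bosonization?
\item[$(b)$] is the base of a maximal such description determined by the Hopf algebra?
\end{enumerate}
We answer both for all finite tensor categories.

Radford's theorem applies to Hopf algebras graded by the non-negative integers. Our first result treats gradings with degrees of both signs.

\begin{mainthm}\label{thm:A}
Let $A=\bigoplus_{n\in\Z}A^n$ be a finite-dimensional graded Hopf algebra. There are a subalgebra $L\subseteq A^0$ and graded left coideal subalgebras $N_+\subseteq \kk\oplus A^{>0}$ and $N_-\subseteq\kk\oplus A^{<0}$ with the following properties.
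\begin{enumerate}
\item[(i)] The multiplication $N_-\ot L\ot N_+\to A$ is bijective.
\item[(ii)] The component of bidegree $(0,0)$ of the comultiplication makes $L$ a Hopf algebra. Its dimension is that of the highest non-zero component of $A$.
\item[(iii)] The simple modules, respectively comodules, of $A$ are in bijection with those of $L$.
\item[(iv)] $A$ is Morita equivalent to a bosonization $R\#L$, where $R$ is a connected graded Hopf algebra in ${}^L_L\mathcal{YD}$.
\end{enumerate}
\end{mainthm}

Triangular decompositions are the starting point of the highest weight theory in \cite{HN, BT, V}, where they are assumed or come from an explicit construction such as double bosonization \cite{Ma}. Theorem \ref{thm:A} says that for Hopf algebras the grading alone provides one. Part (iv) extends the partial dualization of \cite{HS, BLS} to a situation where no Hopf projection is given.

A grading is an action of a torus. The Morita invariant version of the automorphism group is the Brauer--Picard group $\BrPic(\cC)$, the group of braided autoequivalences of the Drinfeld center $\ZZ(\cC)$. It is a linear algebraic group, see \cite{DEN} and Lemma \ref{lem:torus}. We call $\cC$ \emph{cuspidal} if $\BrPic(\cC)$ contains no non-trivial torus. For instance, fusion categories in characteristic zero are cuspidal. For a Hopf algebra $R$ in $\ZZ(\cK)$, we write $R\rtimes\cK$ for the tensor category of $R$-modules in $\cK$. Our main result is the following.

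\begin{mainthm}\label{thm:B}
Let $\cC$ be a finite tensor category.
\begin{enumerate}
\item[(i)] $\cC$ is Morita equivalent to $R\rtimes\cK$, for some $\cK$ and some connected graded Hopf algebra $R\neq\one$ in $\ZZ(\cK)$, if and only if $\cC$ is not cuspidal.
\item[(ii)] $\cC$ is Morita equivalent to $R_1\rtimes(R_2\rtimes\cdots(R_s\rtimes\cK))$ for some $s\geq0$, where $\cK$ is cuspidal and the $R_i$ are connected graded Hopf algebras.
\item[(iii)] The Morita class of $\cK$ in \textup{(ii)} depends only on the Morita class of $\cC$.
\end{enumerate}
\end{mainthm}

We call the class of $\cK$ the \emph{cuspidal support} of $\cC$, by analogy with Harish-Chandra theory. For the copointed Hopf algebras of \cite{FGM} it is the class of $\operatorname{Rep}\mathbb D_m$. More generally, Theorem \ref{thm:B} implies that in characteristic zero the Morita class of $R\#H$, with $H$ semisimple, determines that of $H$; see Corollary \ref{cor:coradical}.

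The difficulty in Theorem \ref{thm:B} is that a torus acting on $\ZZ(\cC)$ need not preserve $\cC$ or any fiber functor, so Theorem \ref{thm:A} does not apply. We replace the lowest degree of a graded module by the order of vanishing of a graded Frobenius--Perron dimension. This leads to a \emph{Levi category}, which a priori has no duals. We prove that every graded braided finite tensor category contains a canonical commutative exact algebra, an analogue of a dual Verma module, and that in the non-degenerate case its local modules form the Levi category; see Theorem \ref{thm:levi}. Algebras of this kind are an input in the recognition results for quantum groups of \cite{CLR}, while here they are produced from the symmetry. The main external tools are the freeness theorem of Skryabin \cite{Sk}, the characterization of exact algebras by Coulembier, Stroi\'nski and Tubbenhauer \cite{CST}, and the theory of local modules of Shimizu and Yadav \cite{SY}.

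Theorem \ref{thm:B} reduces the classification up to Morita equivalence to that of cuspidal categories and of connected graded Hopf algebras. We do not solve these two problems. In particular, we do not claim that the $R_i$ are Nichols algebras.

Section \ref{sec:prelim} collects the results we quote and two lemmas on tensor functors and algebras. Heights and Levi categories are introduced in Section \ref{sec:gradings}. Theorem \ref{thm:A} is proved in Section \ref{sec:hopf} and Theorem \ref{thm:B} in Section \ref{sec:braided}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
The characteristic of $\kk$ is arbitrary unless stated otherwise. For tensor categories we follow \cite{EGNO, EO}. Tensor functors are exact and faithful, and in a finite tensor category projective and injective objects coincide. Two finite tensor categories are \emph{Morita equivalent} if their centers are braided equivalent. We recall that $\FP\ZZ(\cC)=(\FP\cC)^2$. A braided finite tensor category $\cZ$ is \emph{non-degenerate} if its only objects with trivial double braiding with all objects are the sums of copies of $\one$. Centers are non-degenerate, and $\ZZ(\cZ)\simeq\cZ\boxtimes\cZ^{\rev}$ for non-degenerate $\cZ$ \cite{Sh}.

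The next lemma is well known.

\begin{lema}\label{lem:functors}
Let $F:\cC\to\cD$ be a tensor functor between finite tensor categories.
\begin{enumerate}
\item[(a)] If $F$ is full, then its essential image is closed under subquotients.
\item[(b)] If $F$ is braided and $\cC$ is non-degenerate, then $F$ is full.
\end{enumerate}
\end{lema}

\begin{proof}
(a) We may assume that each object of $\cD$ is a subquotient of some $F(X)$. A projective object, being injective, is then a direct summand of some $F(X)$, so it lies in the essential image. Every object is the cokernel of a map between projectives, hence lies there too.

(b) Let $I$ be the right adjoint of $F$ and $e:FI(\one)\to\one$ the counit. We have $I(\one)\ot Y\simeq IF(Y)$, so an endomorphism $f$ of $I(\one)\ot Y$ is determined by $(e\ot\id)F(f)$. For the double braiding this equals $e\ot \id$, by naturality. Thus $I(\one)$ is a sum of copies of $\one$, and $I(\one)=\one$ because $\Hom(\one,I(\one))=\kk$. Hence $IF\simeq\id$.
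\end{proof}

\subsection{Coideal subalgebras and bosonizations}

\begin{theorem}\cite[Theorem 6.1]{Sk}\label{thm:skryabin}
Let $B$ be a left coideal subalgebra of a finite-dimensional Hopf algebra $A$. Then $B$ is a Frobenius algebra, and every left or right $B$-module in the category ${}^A\cM$ of left $A$-comodules is free over $B$. In particular, $B$ has no non-zero proper right ideal which is a left coideal of $A$. \qed
\end{theorem}

Let $\cK$ be a finite tensor category. A Hopf algebra $R$ in $\ZZ(\cK)$ is \emph{connected graded} if it has a Hopf algebra grading $R=\bigoplus_{j\geq0}R^j$ with $R^0=\one$. One has $\FP(R\rtimes\cK)=\FP R\cdot\FP\cK$. For $\cK={}^L\cM$, the category $R\rtimes\cK$ is the category of comodules over the bosonization of a dual of $R$ by $L$. We use the following categorical form of Radford's theorem.

\begin{theorem}\cite[Theorem 5.17]{BLV}\label{thm:BLV}
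Let $G:\cD\to\cK$ be a tensor functor between finite tensor categories, with left adjoint $G^{l}$. If $G$ has a tensor section, then $R=GG^l(\one)$ is a Hopf algebra in $\ZZ(\cK)$ and $\cD\simeq R\rtimes\cK$. \qed
\end{theorem}

\subsection{Exact algebras}
An algebra $E$ in a finite tensor category $\cC$ is \emph{exact} if its category of modules $\cC_E$ is an exact module category. By \cite{CST}, this holds if and only if $E$ has no non-zero nilpotent ideal. If $E$ is simple, then the bimodules ${}_E\cC_E$ form a finite tensor category and $X\mapsto X\ot E$ gives a braided equivalence $\ZZ(\cC)\simeq\ZZ({}_E\cC_E)$, see \cite{EO, Sc}.

An algebra $N$ in a braided finite tensor category $\cZ$ is \emph{condensable} if it is commutative, exact and $\Hom(\one,N)=\kk$. We write $\cZ_N^{\loc}\subseteq\cZ_N$ for the subcategory of local modules.

\begin{theorem}\cite{SY}\label{thm:SY}
If $N$ is condensable, then $\cZ_N$ is a finite tensor category and $\cZ_N^{\loc}$ is a braided tensor subcategory. The Frobenius--Perron dimension of $M$ in $\cZ_N$ is $\FP M/\FP N$. If $\cZ$ is non-degenerate, then so is $\cZ_N^{\loc}$, and
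\[
\FP\cZ=(\FP N)^2\,\FP\cZ_N^{\loc},\qquad \ZZ(\cZ_N)\simeq\cZ\boxtimes(\cZ_N^{\loc})^{\rev}.\qed
\]
\end{theorem}

Assume that $\cZ$ is non-degenerate. A condensable algebra $C$ is \emph{Lagrangian} if $(\FP C)^2=\FP\cZ$, and then $\ZZ(\cZ_C)\simeq\cZ$. Conversely, the right adjoint of the forgetful functor $\ZZ(\cC)\to\cC$ sends $\one$ to a Lagrangian algebra $C$ with $\ZZ(\cC)_C\simeq\cC$. We call it the \emph{canonical algebra} of $\cC$.

Let $N$ be condensable. A commutative algebra $C$ in $\cZ$ with an algebra map $N\to C$ is the same as a commutative algebra in $\cZ_N^{\loc}$, and it has the same ideals in both categories. Hence $C$ is Lagrangian in $\cZ$ if and only if it is Lagrangian in $\cZ_N^{\loc}$.

The proof of the next lemma adapts the use of left and right centers in the semisimple case \cite{FFRS, DNO}.

\begin{lema}\label{lem:lagrangian}
Let $\cZ$ be non-degenerate and $N$ condensable. If $\cZ$ contains a Lagrangian algebra, then so does $\cZ_N^{\loc}$.
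\end{lema}

\begin{proof}
Let $C'$ be Lagrangian and let $E$ be a simple quotient of the braided tensor product algebra $N\ot C'$. Since $E$ is generated by the images of the commutative algebras $N$ and $C'$, its product $m$ satisfies
\[
m\,c_{E,N}=m\ \text{ on }E\ot N,\qquad m\,c_{C',E}=m\ \text{ on }C'\ot E.
\]
Put $\cF={}_E\cZ_E$, so that $\ZZ(\cF)\simeq\cZ\boxtimes\cZ^{\rev}$. The forgetful functor sends $X\boxtimes\one$ and $\one\boxtimes X$ to $X\ot E$, with the left action defined through $c_{E,X}$ and $c_{X,E}^{-1}$, respectively. The identities above say that the products $N\ot E\to E$ and $C'\ot E\to E$ are bimodule maps for these two structures. By adjunction we get algebra maps from $N\boxtimes\one$ and $\one\boxtimes C'$ to the canonical algebra $D$ of $\cF$.

Thus $D$ is a local module over $\one\boxtimes C'$. By Theorem \ref{thm:SY}, the category of such modules has dimension $\FP\cZ$, so it consists of the free modules $X\boxtimes C'$. Hence $D=C\boxtimes C'$, where $C\boxtimes\one$ is the largest subobject of $D$ in $\cZ\boxtimes\one$. The algebra $C$ is commutative, receives a map from $N$, and satisfies $\Hom(\one,C)=\kk$. It has no non-zero nilpotent ideal because $D$ has none. Finally, $\FP C\cdot\FP C'=\FP D=\FP\cZ$, so $C$ is Lagrangian.
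\end{proof}

\section{Gradings, heights and Levi categories}\label{sec:gradings}

\subsection{Graded tensor categories}
Let $P$ be a projective generator of a finite tensor category $\cC$, and identify $\cC$ with the modules over $\Lambda=\End(P)^{\op}$. The tensor product is given by the $(\Lambda,\Lambda\ot\Lambda)$-bimodule $\Theta=\Hom(P,P\ot P)$. The associativity and unit constraints, and the braiding if there is one, are isomorphisms of bimodules built from $\Lambda$, $\Theta$ and the module $\one$.

A \emph{grading} of $\cC$ consists of $\R$-gradings of $\Lambda$, $\Theta$ and $\one$ for which all these structure maps have degree zero. It is \emph{rational} if the degrees are rational. A \emph{graded object} is a finite-dimensional graded $\Lambda$-module $X$, and its shifts are given by $X\langle a\rangle^j=X^{j-a}$. Graded objects and maps of degree zero form a rigid abelian monoidal category $\cC^{\gr}$; the dual of $X$ is the graded module $\Hom_\Lambda(\Lambda\ot X,\one)$. We have
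\begin{equation}\label{eq:hom}
\Hom_{\cC}(X,Y)=\bigoplus\nolimits_{a\in\R}\Hom_{\cC^{\gr}}(X\langle a\rangle,Y).
\end{equation}
Simple objects and indecomposable projectives admit gradings, unique up to shift \cite{GG}.

The grading can be read off from $\cC^{\gr}$, its shifts and its forgetful functor, using \eqref{eq:hom} and any graded projective generator. We identify gradings that differ only in the choice of this generator. A grading is \emph{trivial} if for some choice everything lies in degree zero. Gradings pass to Deligne products, to modules and bimodules over graded algebras, and to the center: in each case the free objects on graded projectives provide a graded projective generator. A functor is \emph{graded} if it is lifted to graded objects compatibly with shifts.

Let $\cZ$ be braided and take $P$ multiplicity free. The triples of linear automorphisms of $\Lambda$, $\Theta$, $\one$ preserving all structure maps form a linear algebraic group $\mathbf G$. The $\Z$-gradings are the cocharacters of $\mathbf G$. If $T\subseteq\mathbf G$ is a torus, each element of $X_*(T)\ot\R$ defines a grading.

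\begin{lema}\label{lem:torus}
The group $\Aut^{\mathrm{br}}(\cZ)$ of classes of braided autoequivalences is a linear algebraic group. It contains a non-trivial torus if and only if $\cZ$ has a non-trivial rational grading.
\end{lema}

\begin{proof}
Every autoequivalence preserves $P$ up to isomorphism, so $\mathbf G\to\Aut^{\mathrm{br}}(\cZ)$ is onto. Its kernel is the image of the natural homomorphism $\Lambda^\times\to\mathbf G$, a closed normal subgroup. Rational cocharacters lift along surjections of linear algebraic groups. Finally, a rational cocharacter of $\mathbf G$ comes from $\Lambda^\times$ exactly when it can be removed by changing the grading of $P$.
\end{proof}

\subsection{Heights}
Let $\cC$ be a graded finite tensor category.

\begin{lema}\label{lem:height}
There is a unique real function $h$ on non-zero graded objects such that $h(X)$ is the minimum of $h$ over the composition factors of $X$, and
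\[
h(X\langle a\rangle)=h(X)+a,\qquad h(X\ot Y)=h(X)+h(Y).
\]
If the grading is rational, then $h$ is rational on rationally graded objects.
\end{lema}

\begin{proof}
The difference of two such functions is bounded, since there are finitely many simple objects up to shift. Evaluating it on the powers $X^{\ot n}$ shows that it vanishes.

Let $\mathbb F$ be the real closed field of Hahn series in $v$ with real coefficients and exponents, ordered by the sign of the lowest coefficient. By Tarski's principle, the Perron--Frobenius theorem holds over $\mathbb F$. The Grothendieck ring of $\cC^{\gr}$ is free over $\Z[v^{\R}]$, where $v^a$ acts by $\langle a\rangle$, with a finite basis of simple objects. Let $s$ be the sum of this basis. Left multiplication by $s$ has strictly positive entries. Hence there is a unique $\mathbb F$-valued functional $d$ which is positive on the basis, is an eigenvector for this operator, and satisfies $d(\one)=1$; moreover, its eigenvalue is simple. The functional $x\mapsto d(xy)$ has the same eigenvalue, so $d(xy)=d(x)d(y)$.

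Define $h(X)$ as the lowest exponent of $d(X)$. Lowest terms of positive series do not cancel, which gives the required properties. In the rational case $d(X)$ is algebraic over $\mathbb Q(v)$, so $h(X)\in\mathbb Q$.
\end{proof}

We call $h(X)$ the \emph{height} of $X$. Applying the lemma to the opposite grading and changing the sign, we get an additive function $h^+$ which is the maximum of its values on composition factors. We put $h(0)=\infty$ and $h^+(0)=-\infty$. By uniqueness, graded tensor functors preserve $h$ and $h^+$, and
\[
h^+(X)=-h(X^*)=-h({}^*X).
\]
Since $\one$ is a composition factor of $X\ot X^*$, we have $h(X)\leq h^+(X)$ for $X\neq0$. For graded modules or comodules over a graded Hopf algebra, $h$ and $h^+$ are the lowest and the highest degree.

\begin{lema}\label{lem:heightmod}
Let $B$ be a graded condensable algebra in a graded braided category $\cZ$ and put $\cD=\cZ_B$. Then
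\begin{equation}\label{eq:heightmod}
h_{\cD}(M)=h(M)-h(B),\qquad h^+_{\cD}(M)=h^+(M)-h^+(B).
\end{equation}
\end{lema}

\begin{proof}
Let $d$ and $d_\cD$ be the characters from the previous proof. By uniqueness, $d_\cD(X\ot B)=d(X)$. Thus $d$ and $d_\cD$ are both positive eigenvectors for the action of $s$ on the Grothendieck group of $\cD^{\gr}$. This action has strictly positive entries, since for simple $M,M'$ the module $M'$ is a quotient of $X\ot M$, where $X$ underlies $M'\ot_BM^*$. Hence $d=d(B)\,d_\cD$. This gives the first formula, and the opposite grading gives the second.
\end{proof}

\subsection{The Levi category}
Let $\cC_{\geq0}$ and $\cC_{>0}$ be the Serre subcategories of $\cC^{\gr}$ defined by $h\geq0$ and $h>0$. The first is monoidal and the second is a tensor ideal in it.

\begin{definition}
The \emph{Levi category} of $\cC$ is the quotient $\cC^0=\cC_{\geq0}/\cC_{>0}$. We denote the quotient functor by $\pi$.
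\end{definition}

It is an abelian monoidal category, braided if $\cC$ is, with an exact tensor product. The product of non-zero objects is non-zero, by additivity of $h$. Its simple objects are in bijection with those of $\cC$.

We \emph{normalize} $\Lambda$ by taking for $P$ the sum of the projective covers of the simple objects of height $0$. Then $h(X)$ is the lowest degree of the $\Lambda$-module $X$. For any set of degrees $\Sigma\ni0$, the functor $X\mapsto X^0$ identifies the category of modules supported in $\Sigma$, modulo those with $X^0=0$, with the modules over
\begin{equation}\label{eq:levialg}
\Lambda^0\Big/\sum\nolimits_{a\notin\Sigma}\Lambda^{-a}\Lambda^{a}.
\end{equation}
Taking $\Sigma=[0,\infty)$ presents $\cC^0$ as the modules over a finite-dimensional algebra $\overline\Lambda$.

The functor $\pi$ has a right adjoint $\nabla X=\Hom_{\Lambda^{\geq0}}(\Lambda,X)$. It is lax monoidal, braided if $\cC$ is, and has the usual properties:
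\begin{itemize}
\item $\pi\nabla=\id$, and every non-zero graded subobject of $\nabla X$ has height $0$;
\item the unit $Y\to\nabla\pi Y$ has kernel and cokernel in $\cC_{>0}$.
\end{itemize}
By the first property and \eqref{eq:hom}, every simple subobject of $\nabla X$ in $\cC$ is graded. In particular, the algebra $\nabla\one$ has socle $\one$, so it is simple.

\subsection{Positive categories}

\begin{definition}
A graded object $X$ is \emph{pure} if $h(X)\geq0\geq h^+(X)$. The category $\cC$ is \emph{positive} if every $X\in\cC_{\geq0}$ has a pure quotient with kernel in $\cC_{>0}$.
\end{definition}

Pure objects are closed under subquotients, tensor products and duals. If $\cC$ is positive, $\pi$ identifies them with $\cC^0$, which is therefore a finite tensor category. For connected graded $R$, the graded $R$-modules make $R\rtimes\cK$ positive, with Levi category $\cK$. The converse also holds.

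\begin{prop}\label{prop:positive}
Let $\cC$ be positive. The inclusion $\cC^0\to\cC$ has a tensor retraction $G$, which is braided if $\cC$ is a graded braided category. If the grading is rational, then $\cC\simeq R\rtimes\cC^0$ for a connected graded Hopf algebra $R$ in $\ZZ(\cC^0)$.
\end{prop}

\begin{proof}
Normalize $\Lambda$. Applying the definition repeatedly, we see that $X^{\geq j}$ is a submodule of every graded $X$, and that each $X^j$ is a shift of a pure object. Hence $\Lambda$ is non-negatively graded and $\cC^0$ is the category of $\Lambda^0$-modules. Let $G$ be the restriction to $\Lambda^0$.

The tensor product of the filtrations of $X$ and $Y$ has layers $\bigoplus_{i+j=n}X^i\ot Y^j$, and such a layer is a pure object shifted by $n$. So it is the filtration of $X\ot Y$ by degree. This gives isomorphisms $G(X)\ot G(Y)\simeq G(X\ot Y)$, compatible with the constraints and with the braiding. They are natural for homogeneous maps of any degree, hence for all maps between graded objects, and they extend to $\cC$ by exactness.

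Theorem \ref{thm:BLV} now applies with $R=\Lambda\ot_{\Lambda^0}\one$. The adjunction and the tensor structures are homogeneous, so $R$ is a graded Hopf algebra with $R^0=\one$. Its degrees are non-negative rationals, and we rescale them to be integers.
\end{proof}

The following lemma is our source of positive categories.

\begin{lema}\label{lem:criterion}
Let $B=\nabla B_0$ for a non-zero algebra $B_0$ in $\cC^0$. Let $\cD$ be either ${}_B\cC_B$ or, if $\cC$ is braided and $B$ is commutative, $\cC_B$. Assume that $\cD$ is a finite tensor category satisfying \eqref{eq:heightmod}.
\begin{enumerate}
\item[(a)] If $h^+(\nabla X)\leq h^+(B)$ for all $X\in\cC^0$, then $\cD$ is positive.
\item[(b)] If $\cD$ is positive and $B_0=\one$, then $\nabla$ is a monoidal equivalence from $\cC^0$ to the pure objects of $\cD$.
\end{enumerate}
\end{lema}

\begin{proof}
Note that $h_\cD=h$, because $h(B)=0$. For $M\in\cD_{\geq0}$, the unit $M\to\nabla\pi M$ is a morphism in $\cD$, since the adjunction is monoidal.

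(a) The kernel of this morphism has positive height, and its target is pure in $\cD$ by \eqref{eq:heightmod}.

(b) For $X\in\cC^0$, the object $\nabla X\in\cD_{\geq0}$ has no non-zero subobject of positive height, so it is pure. For pure $M$, the kernel and cokernel of $M\to\nabla\pi M$ are pure and lie in $\cD_{>0}$, so they vanish. Thus $\pi$ is inverse to $\nabla$. It is monoidal since it is exact and $\pi B=\one$.
\end{proof}

\section{Graded Hopf algebras}\label{sec:hopf}

Let $A$ be a finite-dimensional $\Z$-graded Hopf algebra with highest degree $m$. The constructions below imitate the big cell of an algebraic group with respect to a cocharacter.

\subsection{The Hopf algebra $L$}
Define
\[
B=B(A)=\{a\in A:\ \Delta(a)\in A\ot A^{\geq0}\},\qquad L=B^0.
\]
Then $B$ is a graded left coideal subalgebra contained in $A^{\geq0}$, and it contains $A^m$. The projection $p:B\to L$ is an algebra map, and so is $\rho=(\id\ot p)\Delta|_B$. Coassociativity shows that $\rho(B)\subseteq B\ot L$. It also shows that $\rho$ makes $L$ a bialgebra and $B$ a right $L$-comodule algebra, and that $\rho$ commutes with the left coaction of $A$.

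\begin{lema}\label{lem:antipode}
The bialgebra $L$ is a Hopf algebra.
\end{lema}

\begin{proof}
Let $J\neq0$ be a right ideal and left coideal of $L$. Then $\rho^{-1}(B\ot J)$ is a right ideal of $B$ and a left coideal of $A$, and its intersection with $L$ is $J$. By Theorem \ref{thm:skryabin} it equals $B$, so $J=L$.

The operators $x\mapsto f(x_{(1)})x_{(2)}l$ on $L$, with $f\in L^*$ and $l\in L$, span a subalgebra of $\End(L)$. We have just shown that it acts irreducibly, so it is all of $\End(L)$ by Burnside's theorem. Writing $x\mapsto\varepsilon(x)1$ in this form, we find $T\in\End(L)$ with $x_{(2)}T(x_{(1)})=\varepsilon(x)1$. As $L$ is finite-dimensional, $T$ is an antipode for $L^{\cop}$, and $L$ is a Hopf algebra.
\end{proof}

Let $N=N(A)=B^{\operatorname{co}L}$. It is a graded left coideal subalgebra of $A$ with $N^0=\kk$. By the fundamental theorem of Hopf modules, multiplication gives
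\begin{equation}\label{eq:NL}
N\ot L\simeq B\simeq L\ot N.
\end{equation}
Hence the highest degree of $N$ is $m$. Since $N$ is local and Frobenius, its socle is one-dimensional and equals $N^m$. Consequently,
\begin{equation}\label{eq:top}
A^m=B^m\ \text{ is a free left $L$-module of rank one.}
\end{equation}
We set $N_+=N$, and we denote by $N_-$ the same subalgebra for the opposite grading.

\subsection{The triangular decomposition}

\begin{lema}\label{lem:triangular}
Let $I=A^{<0}A$. The maps $B\to A/I$ and $N_-\ot B\to A$ are bijective.
\end{lema}

\begin{proof}
By Theorem \ref{thm:skryabin}, $A$ is a free left module over the connected graded algebra $N_-$. So $A\simeq N_-\ot(A/N_-^{<0}A)$ as graded spaces. Since $A$ and $N_-$ have the same lowest degree, $A/N_-^{<0}A$ lies in non-negative degrees. Therefore $N_-^{<0}A=I$. By Nakayama's lemma and a dimension count, the second assertion follows from the first.

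Grade $A'=(A^*)^{\cop}$ by $A'^{\,n}=(A^n)^*$. The annihilator of $I$ is $B(A')$. Let $N'=N(A')\subseteq B(A')$, whose highest degree is also $m$. Under $a\leftharpoonup f=f(a_{(1)})a_{(2)}$, the space $A$ is a free $A^*$-module, hence a free $N'$-module. Elements of $N'^{\,j}$ lower the degree by $j$. The graded subspace $B\cap I$ is stable under $N'$, because $B$ is a left coideal and $I$ is a coideal on which $N'$ vanishes.

Suppose that $B\cap I\neq0$, and let $a\neq0$ be a homogeneous element of it of least degree $n\geq0$. Then $a$ is killed by $N'^{\,>0}$. By freeness, $a\in A^{n+m}\leftharpoonup N'^{\,m}$, which forces $n=0$. So $a\in L$ and $a\in\sum_{j>0}A^{-j}A^j$. Then $aA^m=0$, contradicting \eqref{eq:top}.

Thus $B\to A/I$ is injective and $\dim B(A)\leq\dim B(A')$. Since $A''=A^{\op,\cop}$ is isomorphic to $A$ through the antipode, the opposite inequality holds as well.
\end{proof}

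\noindent\textit{Proof of Theorem \ref{thm:A}.}
Parts (i) and (ii) follow from Lemmata \ref{lem:antipode} and \ref{lem:triangular}, together with \eqref{eq:NL} and \eqref{eq:top}.

Lemma \ref{lem:triangular} gives an algebra isomorphism $L\simeq A^0/\sum_{j>0}A^{-j}A^j$. By \eqref{eq:levialg} for $\Sigma=(-\infty,0]$, passing to the component of highest degree gives the bijection between simple modules in (iii).

Let $\cC={}^A\cM$, graded by the graded comodules. If $M\in\cC_{\geq0}$, the matrix coefficients of the coaction with values in $M^0$ lie in $B$. Hence $M^0$ is a left $L$-comodule. The functor $M\mapsto M^0$ is exact and monoidal, with kernel $\cC_{>0}$ and fully faithful right adjoint $X\mapsto B\,\square_LX$. So $\cC^0\simeq{}^L\cM$ and $\nabla X=B\,\square_LX$, which completes (iii).

We have $\nabla\kk=N$ and $h^+(\nabla X)\leq m=h^+(N)$. As $N$ is a simple algebra in $\cC$, the category $\cD={}_N\cC_N$ is Morita equivalent to $\cC$. Its graded objects are graded free over $N$ on each side. Hence the right-hand sides of \eqref{eq:heightmod} are additive for $\ot_N$, and \eqref{eq:heightmod} holds by the uniqueness in Lemma \ref{lem:height}. By Lemma \ref{lem:criterion}, $\cD$ is positive with $\cD^0\simeq{}^L\cM$. Part (iv) now follows from Proposition \ref{prop:positive}.\qed

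\begin{cor}
Assume that $\operatorname{char}\kk=0$ and that $L$ is the algebra of an abelian group $\Gamma$; this holds for instance if $\dim A^m$ is prime. Then $A$ is Morita equivalent to the bosonization by $\kk\Gamma$ of a Nichols algebra of diagonal type.
\end{cor}

\begin{proof}
Hopf algebras of prime dimension are group algebras \cite{Zh}. The Hopf algebra $R\#\kk\Gamma$ is pointed with group $\Gamma$, so it is a cocycle deformation of such a bosonization by \cite{An, AG}.
\end{proof}

\begin{obs}
Theorem \ref{thm:A} also gives information on Hopf algebras without a grading. Call a Hopf algebra of dimension $n$ \emph{stable} if its automorphism group is finite and its $GL_n$-orbit in the variety of Hopf algebra structures is closed. By the Hilbert--Mumford criterion \cite{MFK}, a Hopf algebra which is not stable has a Hopf filtration whose associated graded algebra is not concentrated in degree zero. It is therefore a filtered deformation of some $N_-\ot L\ot N_+$ with $\dim L$ a proper divisor of $n$.
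\end{obs}

\section{The cuspidal support}\label{sec:braided}

\subsection{The Levi category of a braided category}

\begin{theorem}\label{thm:levi}
Let $\cZ$ be a graded braided finite tensor category and $N=\nabla\one$.
\begin{enumerate}
\item[(a)] The algebra $N$ is condensable and $\cZ_N$ is positive.
\item[(b)] The pure objects of $\cZ_N$ are local, and $\nabla$ is a braided equivalence from $\cZ^0$ onto them. In particular, $\cZ^0$ is a braided finite tensor category.
\item[(c)] If $\cZ$ is non-degenerate, then every local module admits a pure grading, so that $\cZ^0\simeq\cZ_N^{\loc}$. In this case the grading is trivial if and only if $N=\one$.
\end{enumerate}
\end{theorem}

\begin{proof}
The algebra $N$ is commutative and has socle $\one$, so it is condensable. To prove that $\cZ_N$ is positive we embed it in a larger category to which Lemma \ref{lem:criterion} applies.

\smallbreak
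\noindent\emph{Step 1: an algebra $B$.}
Let $\cZ^{\op}$ be the opposite abelian category, with $X^{\op}\ot Y^{\op}=(X\ot Y)^{\op}$ and braiding $(c_{X,Y}^{-1})^{\op}$. We grade it by $Y^{\op}\langle a\rangle=(Y\langle a\rangle)^{\op}$. Let $\cE=\cZ\boxtimes\cZ^{\op}$, with the total grading. By uniqueness,
\[
h(X\boxtimes Y^{\op})=h(X)+h(Y),\qquad h^+(X\boxtimes Y^{\op})=h^+(X)+h^+(Y).
\]
In a tensor product of graded algebras, an element of bidegree $(a,-a)$ with $a\neq0$ is a product whose right factor has negative degree. Hence \eqref{eq:levialg} gives $\cE^0=\cZ^0\boxtimes(\cZ^0)^{\op}$. This is the category of $\overline\Lambda$-bimodules, with $X\boxtimes Y^{\op}$ corresponding to $X\ot_\kk\Hom_\kk(Y,\kk)$.

Consider the coend
\[
B_0=\int^{X\in\cZ^0}X\boxtimes X^{\op}=\Hom_\kk(\overline\Lambda,\kk).
\]
Its structure maps $i_X$ are given by matrix coefficients, and $i_X\neq0$ for $X\neq0$. We have
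\begin{equation}\label{eq:coend}
\Hom(X\boxtimes Y^{\op},B_0)\simeq\Hom_{\cZ^0}(X,Y).
\end{equation}
The rule $i_X\cdot i_Y=i_{X\ot Y}$ makes $B_0$ an algebra, which is commutative by dinaturality. None of this requires duals in $\cZ^0$.

By \eqref{eq:coend}, each simple subobject of $B_0$ is the image of $i_S$ for a simple $S$. Its $n$-th power is the image of $i_{S^{\ot n}}$, which is not zero. Let $B=\nabla B_0\in\cE$. Every simple subobject of $B$ is graded of height $0$, so applying $\pi$ shows that it is not nilpotent. Thus $B$ has no non-zero nilpotent ideal. Also $\Hom(\one,B)=\kk$ by \eqref{eq:coend}. Hence $B$ is condensable.

\smallbreak
\noindent\emph{Step 2: $\cE_B$ is positive.}
For a graded simple $S\in\cZ$, let $P_S$ and $I_S$ be its graded projective cover and injective hull. Put
\[
m_1=\max_S\big(h^+(S)-h(P_S)\big),\qquad m_2=\max_S\big(h^+(S)-h(I_S)\big).
\]
Let $S_1\boxtimes S_2^{\op}$ be a composition factor of $\nabla X$, with $X\in\cE^0$. There is a non-zero map from its projective cover $P_{S_1}\boxtimes I_{S_2}^{\op}$ to $\nabla X$, and the image has height $0$. So $h(P_{S_1})+h(I_{S_2})\leq0$, and therefore
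\[
h^+(\nabla X)\leq m_1+m_2.
\]

We claim that $B$ attains this bound. Choose simple objects $S_1,S_2$ with $h^+(S_i)=m_i$ and $h(P_{S_1})=h(I_{S_2})=0$. The projective object $P_{S_1}\ot I_{S_2}$ has an indecomposable graded summand $Q$ of height $0$. Write $Q=P_{T_1}=I_{T_2}$ with $T_1,T_2$ simple. The maps $P_{S_1}\ot I_{S_2}\to T_1$ and $T_2\to P_{S_1}\ot I_{S_2}$ correspond to non-zero maps
\[
P_{S_1}\to T_1\ot I_{S_2}^*,\qquad P_{S_1}^*\ot T_2\to I_{S_2}.
\]
So $S_1$ is a composition factor of $T_1\ot I_{S_2}^*$, and $S_2$ is one of $P_{S_1}^*\ot T_2$. Since $h^+(I_{S_2}^*)=h^+(P_{S_1}^*)=0$, we get $h^+(T_i)\geq m_i$ for $i=1,2$. Now $Q\boxtimes Q^{\op}$ is the projective cover of $T_1\boxtimes T_2^{\op}$, and by \eqref{eq:coend}
\[
\Hom_{\cE^{\gr}}(Q\boxtimes Q^{\op},B)\simeq\End(\pi Q)\neq0.
\]
Hence $h^+(B)\geq m_1+m_2$, as claimed. By Lemmata \ref{lem:heightmod} and \ref{lem:criterion}(a), $\cE_B$ is positive.

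\smallbreak
\noindent\emph{Step 3: $\cZ_N$ is positive.}
The unit of $B_0$ gives an algebra map $N\boxtimes\one\to B$. It induces bijections
\begin{equation}\label{eq:BN}
\Hom(X,N)\simeq\Hom(X\boxtimes\one,B)
\end{equation}
for all graded $X\in\cZ$. Indeed, by \eqref{eq:hom} it suffices to consider maps of degree zero. On both sides these factor through the largest quotient of $X$ in $\cZ_{\geq0}$. For $X\in\cZ_{\geq0}$, both sides are $\Hom(\pi X,\one)$ by \eqref{eq:coend}.

Extension of scalars is a graded tensor functor $F:\cZ_N\to\cE_B$. By \eqref{eq:BN} and rigidity, $F$ is full on the free modules over graded objects. These include a projective generator, which is also an injective cogenerator. Since $F$ is exact, it is full. By Lemma \ref{lem:functors}(a) and \eqref{eq:hom}, every graded subobject of $F(M)$ comes from a graded subobject of $M$. As $F$ preserves $h$ and $h^+$, the category $\cZ_N$ is positive. This proves (a).

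\smallbreak
\noindent\emph{Step 4: the Levi category.}
By Lemma \ref{lem:criterion}(b), $\nabla$ is a monoidal equivalence onto the pure objects of $\cZ_N$. Two maps $N\ot\nabla X\to\nabla X$ of degree zero agree if they agree after applying $\pi$. Since $\pi N=\one$, the module $\nabla X$ is local. As $\pi$ is braided, (b) follows.

Assume that $\cZ$ is non-degenerate. The category $\cZ_N^{\loc}$ is graded, because the largest local quotient of a graded module is graded. It is positive with Levi category $\cZ^0$, and it is non-degenerate by Theorem \ref{thm:SY}. The braided retraction $G$ of Proposition \ref{prop:positive} is fully faithful by Lemma \ref{lem:functors}(b). Hence every local module $M$ is isomorphic to the pure object $G(M)$. If $N=\one$, we may therefore choose a pure projective generator of $\cZ$, and the grading is trivial. The converse is clear.
\end{proof}

\begin{obs}
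For a rationally graded non-degenerate $\cZ$, Theorems \ref{thm:levi} and \ref{thm:SY} and Proposition \ref{prop:positive} give
\[
\cZ\boxtimes(\cZ^0)^{\rev}\simeq\ZZ(R\rtimes\cZ^0)
\]
with $R$ connected graded. In this sense $\cZ$ is a quantum double over its Levi category.
\end{obs}

\subsection{Centers}

\begin{prop}\label{prop:centers}
Let $\cC$ be a finite tensor category and $\cZ=\ZZ(\cC)$.
\begin{enumerate}
\item[(a)] For any rational grading of $\cZ$, the category $\cZ^0$ is the center of a finite tensor category. Whenever $\cZ^0\simeq\ZZ(\cK)$, there is a connected graded $R$ such that $\cC$ is Morita equivalent to $R\rtimes\cK$. Moreover, $R=\one$ if and only if the grading is trivial.
\item[(b)] If $\cC=R\rtimes\cK$ with $R$ connected graded, then $\cZ^0\simeq\ZZ(\cK)$ for the induced grading.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N=\nabla\one\in\cZ$ and identify $\cZ^0$ with $\cZ_N^{\loc}$.

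(a) By Lemma \ref{lem:lagrangian}, $\cZ^0$ contains a Lagrangian algebra, so it is a center. Given $\cK$, let $C\in\cZ^0$ be its canonical algebra, with its pure grading. Then $C$ is Lagrangian in $\cZ$, so $\cZ_C$ is Morita equivalent to $\cC$.

Since $C$ is pure in $\cZ_N$, Lemma \ref{lem:heightmod} shows that $h$ and $h^+$ on $\cZ_C$ are the restrictions of those on $\cZ_N$. Let $M$ be a graded $C$-module of non-negative height, and let $M'$ be the kernel of its pure quotient in $\cZ_N$. Then $C\ot_NM'$ has positive height, so it maps to zero in $M/M'$. Thus $M'$ is a $C$-submodule. Hence $\cZ_C$ is positive, with Levi category $(\cZ^0)_C\simeq\cK$, and $\cZ_C\simeq R\rtimes\cK$ by Proposition \ref{prop:positive}. Comparing dimensions gives $\FP R=\FP N$, so the last assertion follows from Theorem \ref{thm:levi}(c).

(b) The forgetful functor $U:\cZ\to\cC$ is graded. So the canonical algebra $C$ of $\cC$ is graded, and $\cZ_C\simeq\cC$ is a graded equivalence. Since $U$ preserves heights, the pure quotient of $U(N)$ is the algebra $\one$. By adjunction there is an algebra map $N\to C$ of degree zero, so $C$ is a graded algebra in $\cZ_N^{\loc}$.

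By Theorem \ref{thm:levi}(c), $C=\bigoplus_jC_j\langle j\rangle$ with each $C_j$ pure. For $j\neq0$ the summand $C_j\langle j\rangle$ is nilpotent. As $C$ is commutative, it generates a nilpotent ideal, so it vanishes. Therefore $C$ is pure, and as in (a) we get $\cK=\cC^0\simeq(\cZ^0)_C$. Since $C$ is Lagrangian in $\cZ^0$, we conclude that $\ZZ(\cK)\simeq\cZ^0$.
\end{proof}

\subsection{Comparison of gradings}
We now write $\cZ^\lambda$ for the Levi category of a braided category $\cZ$ with respect to a grading $\lambda$. If $\lambda,\nu\in X_*(T)\ot\R$ for a torus $T\subseteq\mathbf G$, then $\cZ$ is bigraded and $\nu$ induces a grading of $\cZ^\lambda$. All equivalences in this subsection are braided.

\begin{lema}\label{lem:walls}
\textup{(a)} $\cZ^{-\lambda}\simeq\cZ^\lambda$. \quad
\textup{(b)} $\cZ^{\lambda+\epsilon\nu}\simeq(\cZ^\lambda)^\nu$ for all small $\epsilon>0$.
\end{lema}

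\begin{proof}
(a) Duality interchanges $h$ and $-h^+$. So it identifies $\cZ^{-\lambda}$ with the category obtained from $\cZ^\lambda$ by reversing both the arrows and the tensor product. The latter is equivalent to $\cZ^\lambda$, which is rigid by Theorem \ref{thm:levi}.

(b) Normalize the bigrading of $\Lambda$ so that the simple objects of bidegree $(0,0)$ have height $0$ in $\cZ$ for $\lambda$, and their images have height $0$ in $\cZ^\lambda$ for $\nu$. Then the lexicographically least bidegree is additive on tensor products.

Consider the finitely many bidegrees $(a,b)$ occurring in $\Lambda$ or in a tensor product of two such simple objects. Choose $\epsilon$ so small that, for $0<\delta\leq2\epsilon$, the sign of $a+\delta b$ is the lexicographic sign of each of them. Then the least value of $a+\delta b$ is additive on tensor products. By Lemma \ref{lem:height}, it is the height for $\lambda+\delta\nu$.

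It follows that the bigraded objects supported in
\[
\Sigma=\{(a,b):\ a\geq0,\ a+2\epsilon b\geq0\}
\]
form a monoidal category. On $\Sigma\setminus\{0\}$ both $a+\epsilon b$ and the lexicographic sign are positive. Hence the quotient of this category by the objects with $X^{(0,0)}=0$ has braided monoidal functors to $\cZ^{\lambda+\epsilon\nu}$ and to $(\cZ^\lambda)^\nu$. By \eqref{eq:levialg}, the functor $X\mapsto X^{(0,0)}$ identifies each of the three categories with the modules over $\Lambda^{(0,0)}/\sum_\gamma\Lambda^{-\gamma}\Lambda^\gamma$, where $\gamma$ runs over the lexicographically negative bidegrees. So both functors are equivalences.
\end{proof}

\begin{lema}\label{lem:diamond}
Let $\lambda,\mu$ be rational gradings of $\cZ$. Then $\cZ^\lambda$ and $\cZ^\mu$ have rational gradings with equivalent Levi categories.
\end{lema}

\begin{proof}
Conjugate gradings have equivalent Levi categories, and the maximal tori of $\mathbf G$ are conjugate. So we may assume that $\lambda,\mu\in X_*(T)\ot\mathbb Q$ for a single torus $T$. Put $\nu=\mu-\lambda$ and $\lambda_t=\lambda+t\nu$ for $t\in\R$. By Lemma \ref{lem:walls}, for each $t$ and all small $\epsilon>0$,
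\[
\cZ^{\lambda_{t+\epsilon}}\simeq(\cZ^{\lambda_t})^{\nu}\simeq(\cZ^{\lambda_t})^{-\nu}\simeq\cZ^{\lambda_{t-\epsilon}}.
\]
Thus the class of $\cZ^{\lambda_u}$ is constant for $u$ in a punctured neighborhood of $t$, where it equals the class of $(\cZ^{\lambda_t})^\nu$. Any two such neighborhoods that overlap give the same class, so the class of $(\cZ^{\lambda_t})^\nu$ is a locally constant function of $t$. Comparing $t=0$ and $t=1$ gives $(\cZ^\lambda)^\nu\simeq(\cZ^\mu)^\nu$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:B}.}
By Lemma \ref{lem:torus}, $\cC$ is cuspidal if and only if all rational gradings of $\ZZ(\cC)$ are trivial. Passing to the Levi category of a non-trivial grading divides the dimension of a non-degenerate category by $(\FP N)^2\geq4$. We may therefore argue by induction on the dimension.

(i) If $\cC$ is not cuspidal, apply Proposition \ref{prop:centers}(a). Conversely, if $R\neq\one$, then by Proposition \ref{prop:centers}(b) the category $\ZZ(R\rtimes\cK)$ has a Levi category of smaller dimension. So its grading is not trivial.

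(ii) If $\cC$ is cuspidal, take $s=0$. Otherwise choose a non-trivial rational grading of $\ZZ(\cC)$. Its Levi category is a center, so by induction it is the center of some $\cC_1=R_2\rtimes\cdots(R_s\rtimes\cK)$ with $\cK$ cuspidal. By Proposition \ref{prop:centers}(a), $\cC$ is Morita equivalent to $R_1\rtimes\cC_1$.

(iii) Let $\cZ$ be non-degenerate. Call an \emph{end} of $\cZ$ any category that has only trivial rational gradings and is obtained from $\cZ$ by taking Levi categories of rational gradings finitely many times. By Proposition \ref{prop:centers}(b), $\ZZ(\cK)$ is an end of $\ZZ(\cC)$ for every $\cK$ as in (ii). It suffices to show that any two ends of $\cZ$ are equivalent.

This is clear if $\cZ$ has only trivial rational gradings. Otherwise the two are ends of $\cZ^\lambda$ and $\cZ^\mu$ for some non-trivial $\lambda$ and $\mu$. By induction, each of $\cZ^\lambda$ and $\cZ^\mu$ has a single end up to equivalence. By Lemma \ref{lem:diamond}, they have an end in common.\qed

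\smallbreak
We finish with the consequences for the classical lifting method.

\begin{cor}\label{cor:coradical}
Assume that $\operatorname{char}\kk=0$.
\begin{enumerate}
\item[(a)] Let $A$ be a cocycle deformation of $R\#H$, with $H$ semisimple and $R$ finite-dimensional and connected graded. Then the cuspidal support of ${}^A\cM$ is the class of ${}^H\cM$. In particular, the Morita class of $A$ determines $\dim R$ and the Morita class of $H$.
\item[(b)] A finite tensor category with semisimple cuspidal support is Morita equivalent to one in which the tensor product of simple objects is semisimple.
\end{enumerate}
\end{cor}

\begin{proof}
(a) The center of a fusion category is semisimple \cite{EGNO}. For any grading of it, $\nabla\one$ equals its socle $\one$, so the grading is trivial by Theorem \ref{thm:levi}(c). Hence ${}^H\cM$ is cuspidal. Since ${}^A\cM\simeq{}^{R\#H}\cM$ is a bosonization over ${}^H\cM$, Theorem \ref{thm:B}(iii) applies. Both $\dim A$ and $\dim H$ are Morita invariants, so $\dim R$ is determined as well.

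(b) The simple objects of $R_1\rtimes\cdots(R_s\rtimes\cK)$ are those of its tensor subcategory $\cK$.
\end{proof}

The copointed Hopf algebras classified in \cite{FGM} are cocycle deformations of $\bigwedge M\#\kk^{\mathbb D_m}$. By Corollary \ref{cor:coradical}, two of them can be Morita equivalent only if they have the same $m$ and the same $\dim M$.

\end{document}
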